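# Isomorphism of uncountable models is complete analytic, and the Borel Main Gap holds in ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\kappa$ be any uncountable cardinal with $\kappa^{<\kappa}=\kappa$. We prove in ZFC that every analytic equivalence relation on ${}^\kappa\kappa$ reduces continuously to isomorphism of the models of size $\kappa$ of any countable unstable theory. The same holds for superstable theories with DOP or OTOP. We also prove the Friedman–Hyttinen–Kulikov conjecture at every such $\kappa$: the isomorphism relation of a classifiable theory lies strictly below that of every non-classifiable theory.

## 1. Introduction

Shelah [E59] proved that if a class of Ehrenfeucht–Mostowski models $M_I$ orders its skeletons, then it has $2^\lambda$ non-isomorphic members in every uncountable cardinal $\lambda$ at least the size of the vocabulary. He remarks that it would be nice to prove $I\not\cong J\Rightarrow M_I\not\cong M_J$, but that "this does not seem realistic". Counting models does not tell us how hard the isomorphism problem is. Friedman, Hyttinen and Kulikov [FHK] proposed to measure this by Borel reducibility.

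Throughout, **$\kappa$ is uncountable and $\kappa^{<\kappa}=\kappa$**, the standing hypothesis of that subject. The space ${}^\kappa\kappa$ carries the topology generated by initial segments. Borel sets are generated from open sets by complements and unions of length $\kappa$. Analytic sets are projections of closed sets. We write $\le_c$ and $\le_B$ for continuous and Borel reducibility of equivalence relations.

For a complete first-order theory $T$, let $\cong_T$ be isomorphism of the models of $T$ with universe $\kappa$. It is analytic. We call it *complete* if $E\le_c{\cong_T}$ for every analytic equivalence relation $E$. A countable theory is *classifiable* if it is superstable and has neither DOP nor OTOP.

### Previous results

*Is isomorphism complete?* For countable structures it never is, because isomorphism classes are Borel. Hyttinen and Kulikov [HK] proved completeness for dense linear orders assuming $V=L$, for $\kappa$ the successor of a regular cardinal. In ZFC they obtained completeness only among isomorphism relations. Completeness for non-classifiable theories was later obtained, for suitable $\kappa$, in $L$ and in forcing extensions [HKM2, FMR, Mo1, Mo2]. In ZFC, completeness was known for bi-embeddability [CMM]. To my knowledge it was not known for any isomorphism relation.

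*Is the Main Gap visible in Borel reducibility?* The Friedman–Hyttinen–Kulikov conjecture says that ${\cong_T}\le_B{\cong_{T'}}$ whenever $T$ is classifiable and $T'$ is not; see [KLLS, Question 3.45] and the final question of [HKM1]. Moreno [Mo2] proved it when $\kappa=\lambda^+=2^\lambda$ and $2^{\mathfrak c}\le\lambda=\lambda^{\omega_1}$. Outside the DOP case, $\kappa=\lambda^+=2^\lambda$ and $\lambda=\lambda^\omega$ suffice. These hypotheses exclude $\aleph_1$, $\aleph_{\omega+1}$ and all inaccessible cardinals. For inaccessible $\kappa$ there are partial results. The most recent, by Feldman and Moreno [FM], assumes that $T$ has fewer than $\kappa$ models and that $T'$ is unstable or superstable.

### New results

**Theorem A.** *Suppose that $T$ is unstable and $|T|<\kappa$, or that $T$ is countable and superstable with DOP or OTOP. Then $\cong_T$ is complete.*

In particular, isomorphism is complete for linear orders, graphs, Boolean algebras and real closed fields of size $\kappa$. The hypothesis cannot be weakened to "non-classifiable": by [HK], it is consistent that a certain stable unsuperstable theory has an incomplete isomorphism relation.

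**Theorem B.** *Let $T,T'$ be countable, with $T$ classifiable and $T'$ not. Then ${\cong_T}\le_c{\cong_{T'}}$ and ${\cong_{T'}}\not\le_B{\cong_T}$.*

Theorem A follows from a statement about the templates of [E59]. Let $\Phi$ be a template proper for linear orders, with $|\tau_\Phi|<\kappa$, whose skeleton consists of $k$-tuples $a_s$ with $k<\omega$. Let $\tau\subseteq\tau_\Phi$. Say that $(\Phi,\tau)$ *orders its skeleton* if there is an isomorphism-invariant assignment $M\mapsto R^M\subseteq M^k\times M^k$ on $\tau$-structures such that, whenever $|I|=\kappa$,
$$\mathrm{EM}_\tau(I,\Phi)\models R(a_s,a_t)\iff s<t .$$
Thus $R$ may be a formula of any logic.

**Theorem C.** *For every analytic equivalence relation $E$ on ${}^\kappa\kappa$ there is a continuous map $x\mapsto I_x$ into the linear orders of size $\kappa$ such that, for every $(\Phi,\tau)$ that orders its skeleton,*
$$xEy\iff I_x\cong I_y\iff \mathrm{EM}_\tau(I_x,\Phi)\cong \mathrm{EM}_\tau(I_y,\Phi).$$

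Taking $E$ to be isomorphism of linear orders gives the implication Shelah asked for, after one recoding of the index orders that works for all templates at once.

For the stable unsuperstable case of Theorem B we need a second construction. Let $S=\{\delta<\kappa:\operatorname{cf}\delta=\omega\}$. For $\delta\in S$ fix a $\mathbb Q$-vector space $W_\delta$ of cardinality $|\delta|^{\aleph_0}$. For $f,g\in\prod_{\delta\in S}W_\delta$, put $fE_\omega g$ if $\{\delta\in S:f(\delta)\ne g(\delta)\}$ is nonstationary.

**Theorem D.** *If $T$ is unsuperstable and $|T|<\kappa$, then $E_\omega\le_c{\cong_T}$.*

The main idea is to regard the witnesses of an analytic relation as the edges of a graph, and to pass to the free abelian group on the edges. Equivalent points then give structures that differ by a translation. Since $\operatorname{cf}\kappa>\omega$, the inverse limit of these groups contains only finite sums of edges, so no false equivalences arise.

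Several ingredients have precedents. Finite chains of witnesses appear in the Louveau–Rosendal normal form [LR]. The invariants in §4 refine those of [E59, §3]. Section 6 uses a diagonalization in the style of Bernstein sets and Shelah's black boxes, and a reflection argument modelled on Shelah's proofs for trees. The game argument in §7 is that of Hyttinen and Moreno [HM], with a count of the colours added.

### Conventions

A set is *small* if it has size less than $\kappa$. We write $=^*$ and $\subseteq^*$ for equality and inclusion modulo the nonstationary ideal. Fix an enumeration of $H(\kappa)$ in order type $\kappa$, and let $H_\gamma$ consist of its first $\gamma$ elements. The letter $\theta$ denotes a sufficiently large regular cardinal.

We build families of structures $M_x$ of size $\kappa$ whose elements have names in $H(\kappa)$. Whether a name occurs in $M_x$, and whether given names satisfy a given atomic formula, will depend only on a proper initial segment of $x$. Listing the elements of $M_x$ in the order of their first names then gives a continuous map into the structures with universe $\kappa$. This property is preserved by forming EM models, so we do not verify continuity again.

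An analytic equivalence relation on a Borel subset of ${}^\kappa\kappa$, such as $\cong_T$, can be extended by equality to the whole space.

## 2. Analytic equivalence as translation

Fix an analytic equivalence relation $E$ and a closed set $F\subseteq({}^\kappa\kappa)^3$ projecting onto $E$. Call $(x,y,w)\in F$ an *edge from $x$ to $y$*.

For $\alpha\le\kappa$ let $\Gamma_\alpha$ be the free abelian group on $\{e{\restriction}\alpha:e\in F\}$, where restriction is coordinatewise. Define a homomorphism $\partial$ from $\Gamma_\alpha$ to the free abelian group on ${}^\alpha\kappa$ by
$$\partial(u,v,w)=[v]-[u].$$
The restriction maps extend to homomorphisms, and these commute with $\partial$.

**Lemma 2.1.** *Let $c_\alpha\in\Gamma_\alpha$ for $\alpha<\kappa$. Suppose $c_\beta{\restriction}\alpha=c_\alpha$ for $\alpha<\beta$, and $\partial c_\alpha=[z{\restriction}\alpha]-[y{\restriction}\alpha]$ for all $\alpha$. Then $zEy$.*

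*Proof.* The size of the support of $c_\alpha$ is finite and nondecreasing in $\alpha$. As $\operatorname{cf}\kappa>\omega$, it is eventually constant. From that point on, restriction gives bijections between the supports and preserves coefficients. Since $F$ is closed, there is $c\in\Gamma_\kappa$ with $c{\restriction}\alpha=c_\alpha$ for all $\alpha$. Then $\partial c=[z]-[y]$.

The natural homomorphism onto the free abelian group on ${}^\kappa\kappa/E$ kills the boundary of every edge. So it kills $[z]-[y]$. ∎

Fix pairwise disjoint stationary sets $S_{i,j}\subseteq S\setminus(i+1)$ for $i,j<\kappa$. For $u\in{}^{\le\kappa}\kappa$ put
$$S_u=\bigcup_{i\in\operatorname{dom}u}S_{i,u(i)} .$$
For $x,z\in{}^\kappa\kappa$, the set $S_x$ is stationary and co-stationary, $\delta\in S_x$ if and only if $\delta\in S_{x\restriction\delta}$, and
$$S_z\subseteq^*S_x\ \Longrightarrow\ z=x.\tag{1}$$

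Let $Q$ be a saturated divisible ordered abelian group of size $\kappa$. It has dimension $\kappa$ over $\mathbb Q$, so we may identify the abstract group $\bigoplus_{\alpha<\kappa}\Gamma_\alpha$ with a subgroup of $Q$. Put $U={}^{<\kappa}Q$. Each $g\in{}^\kappa Q$ acts on $U$ by $(s+g)(\alpha)=s(\alpha)+g(\alpha)$.

Let $D_x\subseteq U$ consist of all sequences $\langle c{\restriction}\alpha:\alpha<\delta\rangle$ such that $\delta\in S$, $c\in\Gamma_\delta$, and for some $u\in{}^\delta\kappa$,
$$\partial c=[u]-[x{\restriction}\delta]\quad\text{and}\quad\delta\in S_u .$$
Here $u$ is determined by $x$ and the sequence. Level $\delta$ of $D_x$ depends only on $x{\restriction}\delta$. For $b\in{}^\kappa Q$ and $D\subseteq U$ put
$$\operatorname{Tr}(b,D)=\{\delta<\kappa:b{\restriction}\delta\in D\}.$$

**Proposition 2.2.**

1. *If $xEy$, then $D_y=D_x+g$ for some $g\in{}^\kappa Q$.*
2. $\operatorname{Tr}(0,D_x)=S_x$.
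3. *If $\operatorname{Tr}(b,D_y)$ is unbounded, then it equals $S_z$ for some $z$ with $zEy$.*

*Proof.* For the first claim, take an edge $e$ from $y$ to $x$ and put $g(\alpha)=e{\restriction}\alpha$. Then $\partial c=[u]-[x{\restriction}\delta]$ if and only if $\partial(c+e{\restriction}\delta)=[u]-[y{\restriction}\delta]$.

For the second, the zero sequence forces $u=x{\restriction}\delta$, and $c=0$ has the required boundary.

For the third, the hypothesis gives $b(\alpha)\in\Gamma_\alpha$ and $b(\beta){\restriction}\alpha=b(\alpha)$ for all $\alpha<\beta<\kappa$. The sequences $u$ attached to the elements of $\operatorname{Tr}(b,D_y)$ cohere. Their union $z$ satisfies $\partial b(\alpha)=[z{\restriction}\alpha]-[y{\restriction}\alpha]$ for all $\alpha$, so $zEy$ by Lemma 2.1. If $b{\restriction}\delta\in D_y$, the corresponding $u$ is $z{\restriction}\delta$, so $\delta\in S_z$. If $\delta\in S_z$, then $c=b(\delta)$ witnesses $b{\restriction}\delta\in D_y$. ∎

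## 3. The linear orders

Order $U$ lexicographically, with each sequence preceding its proper extensions. The *cone* of $s$, consisting of $s$ and its extensions, is convex. Translations are automorphisms of this order.

Let $D\subseteq U$ consist of sequences whose lengths lie in $S$. Define
$$J=J(D)=\sum_{s\in U}P_s,\qquad P_s=\begin{cases}\cdots+Q+Q\quad(\omega^*\text{ copies})&\text{if }s\in D,\\ Q&\text{if }s\notin D.\end{cases}$$
By Proposition 2.2(1),
$$xEy\ \Longrightarrow\ J(D_x)\cong J(D_y).\tag{2}$$

A *cut* is a partition $(X,Y)$ of an order with $X<Y$; either part may be empty. It is *small* if $X$ has a small cofinal subset and $Y$ has a small coinitial subset. By saturation, $Q$ has no small cuts.

**Lemma 3.1.** *The small cuts of $J$ are exactly the cuts immediately below $P_s$ for $s\in D$. They have cofinality $\omega$ on both sides.*

*Proof.* If $s$ has limit length, the blocks $P_{s\restriction\alpha}$ with $\alpha<\operatorname{lh}s$ are cofinal below $P_s$. So the indicated cuts have the stated cofinalities.

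Conversely, a small cut of $J$ cannot split a block. It therefore comes from a small cut $(X,Y)$ of $U$. Let $B$ be the set of $t\in X$ that have an extension in $Y$. This is a chain closed under initial segments.

If $B$ had a last element $t$, each cone of a sequence $t^\frown q$ would lie in $X$ or in $Y$, and this would induce a small cut of $Q$. So $B$ has no last element. Put $s=\bigcup B$. If $s$ had length $\kappa$, then $B$ would be cofinal in $X$, contrary to smallness. Thus $s\in U\setminus B$, and the cone of $s$ is a final segment of $X$ or an initial segment of $Y$. A cone has cofinality $\kappa$, so $s=\min Y$. Finally $P_s$ has coinitiality less than $\kappa$, so $s\in D$. ∎

Consequently $J$ is dense and has no endpoints. Since no cut adjacent to a point is small, every nonempty open interval has a nonempty open subinterval missing any given small set.

Let $\bar J$ be the Dedekind completion of $J$ with endpoints added. It is compact and connected. Put $\xi(s)=\inf P_s\in\bar J\setminus J$. The points $\xi(s)$ with $s\in D$ are the *small gaps*. For every $b\in{}^\kappa Q$ the map $\alpha\mapsto\xi(b{\restriction}\alpha)$ is strictly increasing and continuous, where ordinals carry the order topology.

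**Lemma 3.2.** *Let $C\subseteq\kappa$ be a club and $h:C\to\bar J$ continuous. If $Z=\{\delta\in C:h(\delta)\text{ is a small gap}\}$ is stationary and co-stationary, then $Z=^*\operatorname{Tr}(b,D)$ for some $b\in{}^\kappa Q$.*

*Proof.* The map $h$ is not constant on a club. So for each $\alpha\in C$, one of the closed sets $\{\beta:h(\beta)\le h(\alpha)\}$ and $\{\beta:h(\beta)\ge h(\alpha)\}$ is bounded. The same alternative holds for unboundedly many $\alpha$. Hence $h$ is strictly monotone on an unbounded set, and by continuity on the club of its limit points. Shrink $C$ to that club.

Consider a small $N\prec H(\theta)$ containing all these objects, with $\delta=N\cap\kappa\in Z$. Such $\delta$ form an unbounded set. Write $h(\delta)=\xi(s)$ with $s\in D$. Since $h$ is injective and $\delta\notin N$, we have $s\notin N$.

If $h$ were decreasing, points of $J\cap N$ would approach $\xi(s)$ from above. One of them would lie in $P_s$, giving $s\in N$. So $h$ is increasing, and points of $J\cap N$ approach $\xi(s)$ from below.

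Put $K_t=\bigcup_{u\supseteq t}P_u$. The sequences $t$ with $\inf K_t<\sup h\le\sup K_t$ form a chain. Its union $b$ is defined independently of $N$ and belongs to $N$.

Let $\alpha<\operatorname{lh}s$. Some point of $J\cap N$ lies in $K_{s\restriction\alpha}$, so $\alpha<\delta$ and $s{\restriction}\alpha\in N$. We have $h(\beta)\le\sup K_{s\restriction\alpha}$ for all $\beta\in C\cap\delta$, and by elementarity for all $\beta\in C$. Thus $s{\restriction}\alpha\subseteq b$.

It follows that $s\subseteq b$ and $\operatorname{lh}s\le\delta$. As $s\notin N$, we get $s=b{\restriction}\delta$. Hence $b$ has length $\kappa$, and the continuous maps $h$ and $\alpha\mapsto\xi(b{\restriction}\alpha)$ agree on an unbounded set. They therefore agree on a club. ∎

## 4. Recovering traces from a model

Let $J=J(D)$. A set $A$ with a binary relation $R$ is *$J$-presented* if there is a small family of maps $\sigma$, each from the increasing $n(\sigma)$-tuples of $J$ into $A$ with $n(\sigma)<\omega$, whose ranges cover $A$ and which satisfy:

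- **(P1)** The truth of $R(\sigma(\bar t),\rho(\bar s))$ depends only on $\sigma$, $\rho$ and the order type of $\bar t\bar s$.
- **(P2)** For some unary map $a$ in the family, $R(a(s),a(t))$ holds if and only if $s<t$.

Here the order type of a tuple means its quantifier-free type in the order.

Give $2^A$ the product topology. For $c\in A$ define $p_c\in2^A$ by $p_c(d)=1\iff R(c,d)$, and call these points *realized*. Call $p\in 2^A$ *approximable* if on each small subset of $A$ it agrees with some realized point.

A *trace* of $(A,R)$ is a set
$$\{\delta<\kappa:h(\delta)\text{ is not approximable}\},$$
where $h:\kappa\to2^A$ is continuous and $h(\alpha)$ is realized for unboundedly many $\alpha$. The collection of traces depends only on the isomorphism type of $(A,R)$. We compute it by attaching finite supports in $\bar J$ to points of $2^A$.

An *interval* will mean a nonempty open convex subset of $\bar J$. Say that $p\in2^A$ *ignores* an interval $O$ if $p(\rho(\bar s))=p(\rho(\bar s'))$ for every $\rho$ and all increasing tuples $\bar s,\bar s'$ such that, for each $i$, either $s_i=s_i'$ or $s_i,s'_i\in O$. Let $\operatorname{supp}p$ be the set of points of $\bar J$ that lie in no interval ignored by $p$. Let $\Pi_\sigma$ be the closure in $2^A$ of the set of all $p_{\sigma(\bar t)}$.

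**Lemma 4.1.**

1. *$p$ ignores every interval disjoint from $\operatorname{supp}p$.*
2. *If an interval meets $\operatorname{supp}p$, then it meets $\operatorname{supp}q$ for all $q$ in a neighbourhood of $p$. In particular $\{p:|\operatorname{supp}p|\le m\}$ is closed for $m<\omega$.*
3. *The support of $p_{\sigma(\bar t)}$ consists of entries of $\bar t$. Hence $|\operatorname{supp}p|\le n(\sigma)$ for $p\in\Pi_\sigma$.*

*Proof.* Suppose $p$ ignores two intersecting intervals $O_1,O_2$. Given two tuples that differ only within $O_1\cup O_2$, move their entries in $O_1$ into $O_1\cap O_2$, preserving order. The resulting tuples differ only within $O_2$. So $p$ ignores $O_1\cup O_2$.

Now let $O$ miss $\operatorname{supp}p$. Finitely many points of $O$ lie in a compact connected subset of $O$, which is covered by a finite chain of overlapping ignored intervals. This proves (1). Failing to ignore a given interval is an open condition on $p$, so (2) follows from (1). Part (3) follows from (P1) and (2). ∎

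**Lemma 4.2.** *A point $p\in\Pi_\sigma$ is approximable if and only if $\operatorname{supp}p$ contains no small gap.*

*Proof.* Suppose $\zeta\in\operatorname{supp}p$ is a small gap. It has a countable base of intervals. For each of them choose two elements of $A$ witnessing that $p$ does not ignore it. Any $q$ that agrees with $p$ on these countably many elements has $\zeta\in\operatorname{supp}q$. By Lemma 4.1(3), no such $q$ is realized.

Conversely, suppose the support contains no small gap. Take an ultrafilter on tuples along which $p_{\sigma(\bar t)}$ converges to $p$. In the corresponding ultrapower of $J$ we obtain an increasing tuple $\bar t^*$. By (P1),
$$p(\rho(\bar s'))=p_{\sigma(\bar t)}(\rho(\bar s))\quad\text{whenever }\bar t^*\bar s'\text{ and }\bar t\bar s\text{ have the same order type,}\tag{3}$$
for $\bar t,\bar s,\bar s'$ from $J$.

Let $\zeta_1,\dots,\zeta_r$ be the small gaps filled by entries of $\bar t^*$. Choose pairwise disjoint intervals $O_j\ni\zeta_j$ with endpoints in $J$, such that $p$ ignores $O_j$ and every entry of $\bar t^*$ between the endpoints of $O_j$ fills $\zeta_j$.

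Let $B\subseteq A$ be small. Choose a small $J_0\subseteq J$ such that every element of $B$ is of the form $\rho(\bar s)$ with $\bar s$ from $J_0$. Include in $J_0$ the endpoints of the $O_j$ and the entries of $\bar t^*$ that lie in $J$. Choose intervals $O'_j\subseteq O_j$ missing $J_0$.

Form an increasing tuple $\bar t$ in $J$ as follows. Replace the entries of $\bar t^*$ that fill $\zeta_j$ by elements of $O'_j$. Replace the other entries by elements of $J$ with the same order type over $J_0$. This is possible because each of those entries belongs to $J_0$ or fills a cut that is not small.

Given $\bar s$ from $J_0$, move its entries within each $O_j$, preserving order, so that those below $O'_j$ go below $\zeta_j$ and those above $O'_j$ go above $\zeta_j$. Call the result $\bar s'$. Then $\bar t^*\bar s'$ and $\bar t\bar s$ have the same order type. By (3), and because $p$ ignores each $O_j$,
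$$p_{\sigma(\bar t)}(\rho(\bar s))=p(\rho(\bar s'))=p(\rho(\bar s)).$$
So $p_{\sigma(\bar t)}$ agrees with $p$ on $B$. ∎

**Proposition 4.3.** *Let $(A,R)$ be $J(D)$-presented.*

1. *Every set $\operatorname{Tr}(b,D)$ is a trace of $(A,R)$.*
2. *If $Z$ is a stationary, co-stationary trace of $(A,R)$, then for some $b$ the set $\operatorname{Tr}(b,D)$ is stationary and $\operatorname{Tr}(b,D)\subseteq^*Z$.*

*Proof.* (1) For non-limit $\alpha$, put $h(\alpha)=p_{a(t)}$ for some $t\in P_{b\restriction\alpha}$. For limit $\delta$, let $h(\delta)$ be the limit of $p_{a(t)}$ as $t\to\xi(b{\restriction}\delta)$. Since $\xi(b{\restriction}\delta)\notin J$, (P1) shows that this limit exists and that $h$ is continuous. By (P2) and Lemma 4.1, $\operatorname{supp}h(\delta)=\{\xi(b{\restriction}\delta)\}$. Now apply Lemma 4.2.

(2) Let $h$ witness that $Z$ is a trace. The family of maps is small, so for some $\sigma$ the closed set $h^{-1}[\Pi_\sigma]$ is unbounded. Let $m$ be least such that $|\operatorname{supp}h(\alpha)|\le m$ for unboundedly many $\alpha$ in this set. By Lemma 4.1, $m$ is finite, and there is a club $C$ on which $h(\alpha)\in\Pi_\sigma$ and
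$$\operatorname{supp}h(\alpha)=\{h_1(\alpha)<\dots<h_m(\alpha)\}.$$
Applying Lemma 4.1(2) to disjoint intervals around these $m$ points shows that each $h_j:C\to\bar J$ is continuous. By Lemma 4.2,
$$Z\cap C=\bigcup_{j=1}^m\{\delta\in C:h_j(\delta)\text{ is a small gap}\}.$$
One of these sets is stationary. It is co-stationary because $Z$ is. Lemma 3.2 applies to it. ∎

## 5. Proofs of Theorems C and A

### Proof of Theorem C

Since $R$ is an arbitrary invariant relation, we first make the index order homogeneous, as in [E59, Lemma 1.21]. Let $\mathbb Q(J)$ be the field $\mathbb Q(X_t:t\in J)$, ordered so that $X_t$ exceeds all of $\mathbb Q(X_s:s<t)$. Let $I_x$ be the underlying order of $\mathbb Q(J(D_x))$. The map $x\mapsto I_x$ is continuous. By (2), $xEy$ implies $I_x\cong I_y$, and this implies isomorphism of the EM models.

Let $M_x=\mathrm{EM}_\tau(I_x,\Phi)$. We claim that $(M_x^k,R)$ is $J(D_x)$-presented. Every element of $M_x^k$ is obtained by applying a tuple of terms to $a_{r_1(\bar t)},\dots,a_{r_n(\bar t)}$, where the $r_i$ are rational functions evaluated at the variables $X_{\bar t}$. This describes a small family of maps covering $M_x^k$.

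The order type of finitely many such field elements depends only on the rational functions and the order type of their indices. In an ordered field, any two finite tuples of the same order type are related by a piecewise affine order automorphism. That automorphism induces an automorphism of $M_x$, which preserves $R$. This proves (P1). The map $t\mapsto a_{X_t}$ gives (P2).

Suppose $M_x\cong M_y$. By Propositions 2.2(2) and 4.3(1), $S_x$ is a trace of $(M_x^k,R)$, hence of $(M_y^k,R)$. By Propositions 4.3(2) and 2.2(3), there is $z$ with $zEy$ and $S_z\subseteq^*S_x$. By (1), $z=x$. ∎

### Proof of Theorem A

It suffices to find a template for models of $T$ that orders its skeleton. For unstable $T$ this is the Ehrenfeucht–Mostowski theorem [E59, Lemma 1.11(1)].

For the other cases put $\lambda=\beth_{(2^{\aleph_0})^+}$. We use Morley's method in the following form ([Sh, VII, §5], [E59, Theorem 1.18]).

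**(M)** Given a Skolemized structure in a countable vocabulary and a sequence of $\lambda$ distinct $k$-tuples in it, there is a template in that vocabulary such that every finite increasing tuple from a skeleton has the complete type of some increasing tuple from the given sequence.

If $T$ has OTOP, there are a type $q(x,y,z)$ and a model with tuples $a_i$ ($i<\lambda$) in which $q(a_i,a_j,z)$ is realized exactly when $i<j$. Add functions choosing realizations, Skolemize, and apply (M). The relation "$q(x,y,z)$ is realized" orders the skeleton.

Now let $T$ be superstable with DOP. The usual template for this case has size $2^{\aleph_0}$, which may equal $\kappa$. We adapt the construction of [Sh, X, §2] to obtain a countable one.

An *a-model* is an $\mathbf F^a_{\aleph_0}$-saturated model, and $\downarrow$ denotes forking independence. We use these standard facts about superstable theories [Sh, Chapters IV, V and X].

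- **(S1)** Over every set $X$ there is an a-prime model. It contains no uncountable set indiscernible over $X$. For each finite tuple $c$ in it there is a finite $X_0\subseteq X$ with $\operatorname{stp}(c/X_0)\vdash\operatorname{tp}(c/X)$.
- **(S2)** If $N$ is an a-model and $p\in S(N)$ is orthogonal to $\operatorname{tp}(e/N)$, then $p$ has a unique extension to the a-prime model over $Ne$.
- **(S3)** If $p$ is stationary over $B$, $p\perp A$ and $B\downarrow_AC$, then $p\perp AC$.
- **(S4)** Let $p$ be a stationary regular type over a finite tuple $c$ in an a-model $N$. If $\mathbf e$ is a maximal Morley sequence of $p$ in $N$, then $p|c\mathbf e\vdash p|N$.
- **(S5)** DOP gives a-models $M_0\subseteq M_1,M_2$ with $M_1\downarrow_{M_0}M_2$, and a regular type $p$ over the a-prime model $M_3$ over $M_1M_2$, such that $p\perp M_1$ and $p\perp M_2$.

*Finite data.* In the situation of (S5), choose a finite $c\in M_3$ over which $p$ is based and stationary. Choose finite $a\in M_1$ and $b\in M_2$ with $\operatorname{stp}(c/ab)\vdash\operatorname{tp}(c/M_1M_2)$, and a finite $d\in M_0$ with $ab\downarrow_dM_0$. Adjoin $d$ to $a$ and to $b$, and then adjoin $a,b$ to $c$. Now $b\downarrow_dM_1$ and $a\downarrow_dM_2$. We claim that
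$$B\supseteq a\ \text{ and }\ B\downarrow_db\quad\Longrightarrow\quad B\downarrow_ac,\tag{4}$$
and symmetrically with $a$ and $b$ exchanged.

We may assume $B$ is finite. Take $B'\subseteq M_1$ realizing $\operatorname{stp}(B/a)$. Both $B$ and $B'$ are independent from $b$ over $a$, so they have the same strong type over $ab$. Choose $c'$ with $\operatorname{stp}(B'c'/ab)=\operatorname{stp}(Bc/ab)$. All realizations of $\operatorname{stp}(c/ab)$ have the same type over $M_1M_2$, so all are independent from $M_1M_2$ over $ab$. Thus $B'\downarrow_{ab}c'$. Hence $B\downarrow_{ab}c$, which gives (4).

*An array.* Choose $a_i\models\operatorname{stp}(a/d)$ and $b_i\models\operatorname{stp}(b/d)$ for $i<\lambda$, all independent over $d$, and let $X$ be their union. Say that $c'\models\operatorname{tp}(c)$ *lies over* $(i,j)$ if its subtuples corresponding to $a,b$ are $a_i,b_j$. Write $p_{c'}$ for the conjugate of $p|c$ over $c'$. It is orthogonal to $a_i$ and to $b_j$.

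Let $c'$ lie over $(i,j)$, and let $X_j$ be the union of all the tuples of the array other than $b_j$. By (4), $X_j\downarrow_{a_i}c'$. This has two consequences.

(i) Every Morley sequence of $p_{c'}$ is a Morley sequence over $Xc'$, because $p_{c'}\perp a_i$.

(ii) If $c''$ lies over $(k,l)\ne(i,j)$, then $p_{c'}\perp p_{c''}$. By symmetry assume $l\ne j$. From $X_j\downarrow_{a_i}c'$ and $b_l\downarrow_da_ia_k$ we get $b_l\downarrow_da_kc'$. Applying (4) to $c''$ gives $c'\downarrow_{a_k}c''$, and (S3) applies.

Let $N_0$ be a-prime over $X$. For $i<j$ choose $c_{ij}\in N_0$ lying over $(i,j)$, and a maximal Morley sequence $\mathbf e_{ij}$ of $p_{c_{ij}}$ in $N_0$. It is countably infinite, by saturation, (i) and (S1).

Extend $N_0$ by a continuous chain of a-models. At each step realize the nonforking extension of some $p_{c'}$, with $c'$ lying over a pair $(i,j)$ with $i\ge j$, and take the a-prime model. With suitable bookkeeping, the union $N$ contains a Morley sequence of length $\lambda$ of $p_{c'}$ for every such $c'\in N$. By (ii) and (S2), the type $p_{c_{ij}}|N_0$ has a unique extension to $N$ for $i<j$, so it is not realized in $N$. By (S4), $\mathbf e_{ij}$ remains maximal in $N$.

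*The template.* Expand $N$ by countably many functions which, applied to $(a_ib_i,a_jb_j)$ with $i<j$, give $c_{ij}$ and the members of $\mathbf e_{ij}$. Add a function $f$ such that $\langle f(c',a_lb_l):l<\lambda\rangle$ is a Morley sequence of $p_{c'}$ whenever $c'$ lies over a pair $(i,j)$ with $i\ge j$. Skolemize and apply (M) to $\langle a_ib_i:i<\lambda\rangle$.

Let $R(a'b',a''b'')$ say that there is $c'\models\operatorname{tp}(c)$, with designated subtuples $a',b''$, such that $p_{c'}$ has a countable maximal Morley sequence in the model. This is invariant under isomorphism of models of $T$.

Consider the EM model over an uncountable order $I$. For $s<t$ the added functions witness $R(a_sb_s,a_tb_t)$: a term prolonging the Morley sequence would, by (M), prolong some $\mathbf e_{ij}$ in $N$. For $s\ge t$ and any $c'$ lying over $(s,t)$, (M) shows that $\langle f(c',a_ub_u):u\in I\rangle$ is an uncountable Morley sequence of $p_{c'}$. All but countably many of its members are independent over $c'$ from any given countable set. So no countable Morley sequence of $p_{c'}$ is maximal. Thus $R$ orders the skeleton. ∎

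## 6. Unsuperstable theories: proof of Theorem D

### 6.1 Colouring ladders

Call a function $F$ on ${}^{<\omega}\delta$ *$\delta$-approachable* if $F{\restriction}{}^{<\omega}\gamma\in H_\delta$ for all $\gamma<\delta$. For $\delta\in S$ there are at most $|\delta|^{\aleph_0}$ such functions. For every $F:{}^{<\omega}\kappa\to H(\kappa)$, the restriction $F{\restriction}{}^{<\omega}\delta$ is $\delta$-approachable for club many $\delta$.

Let $\mathrm{Seq}$ be the set of finite strictly increasing sequences from $\kappa$. A *ladder on $\delta$* is a strictly increasing $\omega$-sequence with supremum $\delta$.

A *scheme* is a map $t\mapsto s_t$ from ${}^{<\omega}\kappa$ to $\mathrm{Seq}$ such that, for each $t$, the sequences $s_{t^\frown\alpha}$ ($\alpha<\kappa$) are pairwise incomparable proper extensions of $s_t$, and $\max s_{t^\frown\alpha}\ge\alpha$. For $t\in{}^\omega\kappa$ put $s_t=\bigcup_ns_{t\restriction n}$. The map $t\mapsto s_t$ is injective on ${}^\omega\kappa$.

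**Lemma 6.1.** *There is a function $\chi$, assigning an element of $W_\delta$ to each ladder on each $\delta\in S$, with the following property. For any two schemes $s,r$ there is a club $C$ such that, for all $\delta\in C\cap S$ and $k\in W_\delta$, there is $t\in{}^\omega\delta$ for which $s_t$ and $r_t$ are ladders on $\delta$ and $\chi(s_t)=\chi(r_t)=k$.*

*Proof.* Fix $\delta\in S$. Consider the triples $(s,r,k)$ where $k\in W_\delta$ and $s,r$ are $\delta$-approachable restrictions of schemes, with values in ${}^{<\omega}\delta$. List them in order type at most $|\delta|^{\aleph_0}$.

There are $|\delta|^{\aleph_0}$ sequences $t\in{}^\omega\delta$ unbounded in $\delta$, and for each of them $s_t$ and $r_t$ are ladders on $\delta$. When we reach $(s,r,k)$, fewer than $|\delta|^{\aleph_0}$ ladders have been coloured. By injectivity we can choose such a $t$ with $s_t$ and $r_t$ both uncoloured. Give both the colour $k$. At the end, colour the remaining ladders $0$.

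For any two schemes, their restrictions occur in this list for all $\delta\in S$ in some club. ∎

### 6.2 The trees

Let $G\subseteq\prod_{\delta\in S}W_\delta$ be the subspace of functions that vanish from some point below $\kappa$ on. It has size $\kappa$. Fix a basis $\langle v_i:i<\kappa\rangle$, and order $G$ by the sign of the last nonzero coefficient. The span $G_\gamma$ of $\{v_i:i<\gamma\}$ is a convex subgroup. Order $L=\kappa\times G$ lexicographically, and put $L_\gamma=\gamma\times G_\gamma$.

Call $\rho=\langle(\alpha_n,w_n):n<\omega\rangle\in{}^\omega L$ *admissible* if $\langle\alpha_n\rangle$ is a ladder on some $\delta$, and both the coset $w_n+G_\delta$ and the value $w_n(\delta)$ are eventually constant. Write $w_\rho\in W_\delta$ for the eventual value of $w_n(\delta)$. For $f\in\prod_{\delta\in S} W_\delta$, let $\Omega_f$ consist of ${}^{<\omega}L$ and all admissible $\rho$ with
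$$\chi(\langle\alpha_n:n<\omega\rangle)=f(\delta)+w_\rho .\tag{5}$$
This is a tree of size $\kappa$ that depends continuously on $f$.

**Lemma 6.2.** *If $fE_\omega g$, then $\Omega_f$ and $\Omega_g$ are isomorphic as lexicographically ordered trees.*

*Proof.* Let $h=f-g$, and let $h^\beta\in G$ agree with $h$ below $\beta$ and vanish elsewhere. Choose a club $C$ such that $h$ vanishes on $C\cap S$, and $h^\beta\in G_\delta$ whenever $\beta<\delta\in C$. Let $\alpha'$ be the least element of $C$ above $\alpha$. The map
$$(\alpha,w)\mapsto(\alpha,w+h^{\alpha'})$$
is an automorphism of $L$. Apply it coordinatewise.

Let $\langle\alpha_n\rangle$ be a ladder on $\delta$. If $\delta$ is a limit point of $C$, then $h^{\alpha_n'}\in G_\delta$ and $h^{\alpha_n'}(\delta)=0=h(\delta)$ for all $n$. Otherwise $\alpha_n'$ is eventually equal to $\beta=\min(C\setminus\delta)$, and $h^\beta(\delta)=h(\delta)$. So the map preserves admissibility in both directions and adds $h(\delta)$ to $w_\rho$. By (5) it carries $\Omega_f$ onto $\Omega_g$. ∎

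### 6.3 The models

The *shape* of a finite tuple from ${}^{\le\omega}L$ consists of the lengths of its entries, the lengths of their pairwise meets, and their lexicographic order. It is determined by the shapes of pairs. Two tuples $\bar\mu,\bar\mu'$ have *the same shape over* $\bar\rho$ if $\bar\mu\bar\rho$ and $\bar\mu'\bar\rho$ have the same shape. We repeatedly use this observation.

**(O)** If $\nu$ is finite, $\mu\supseteq\nu$ and $\rho\not\supseteq\nu$, then the shape of $(\mu,\rho)$ is determined by the shape of $(\nu,\rho)$ and the length of $\mu$.

Let $T$ be unsuperstable with $|T|<\kappa$, in the vocabulary $\tau$. By [Sh, VII, §3] (see [E59, Lemma 1.11(2)]) there are $\tau$-formulas $\varphi_n$ and a tree template $\Phi$, with $|\tau_\Phi|<\kappa$, such that the following hold for every subtree $\Omega\subseteq{}^{\le\omega}L$.

- $\mathrm{EM}(\Omega,\Phi)$ is a model of $T$ generated by finite tuples $a_\nu$ ($\nu\in\Omega$).
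- The type of $a_{\bar\nu}$ depends only on the shape of $\bar\nu$.
- For infinite $\eta$ and for $\nu$ of length $n$, $\varphi_n(a_\eta,a_\nu)$ holds if and only if $\nu=\eta{\restriction}n$.

Put $M_f=\mathrm{EM}_\tau(\Omega_f,\Phi)$. We write $\sigma(\bar\nu)$ for a tuple of terms evaluated at $a_{\bar\nu}$. In view of Lemma 6.2, the next proposition completes the proof of Theorem D.

**Proposition 6.3.** *If $M_f\cong M_g$, then $fE_\omega g$.*

*Proof.* Let $\pi:M_f\to M_g$ be an isomorphism. For $\nu\in\Omega_f$ write $\pi(a_\nu)=\sigma_\nu(\bar\rho_\nu)$, with $\bar\rho_\nu$ a finite tuple from $\Omega_g$.

Identify an ordinal $\alpha$ with $(\alpha,0)\in L$. A ladder $\eta$ on $\delta$ belongs to $\Omega_f$ exactly when $\chi(\eta)=f(\delta)$. Call such ladders *good*. By Lemma 6.1, for every scheme some $s_t$ is a good ladder. This gives the following principle.

**(†)** Let $s_0\in\mathrm{Seq}$. For each $s\supseteq s_0$ in $\mathrm{Seq}$, let $\mathcal D(s)\subseteq\mathrm{Seq}$ be dense above $s$. Then there is a sequence $s_0\subsetneq s_1\subsetneq\cdots$, with $s_{n+1}\in\mathcal D(s_n)$, whose union is a good ladder.

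Indeed, build a scheme with root $s_0$ by extending each one-point extension of each node $s$ into $\mathcal D(s)$. In particular, every $s\in\mathrm{Seq}$ extends to a good ladder.

For $s\in\mathrm{Seq}$ define
$$A(s)=\{\nu\in{}^{<\omega}L:\text{ for every good }\eta\supseteq s,\text{ some entry of }\bar\rho_\eta\text{ extends }\nu\}.$$
This set is closed under initial segments and increases with $s$. We shall extract from it a continuous map from good ladders to branches of $\Omega_g$, and apply Lemma 6.1 to that map.

**Step 1.** *For all $s_0\in\mathrm{Seq}$ and $\gamma<\kappa$ there is $s\supseteq s_0$ with $A(s)\not\subseteq{}^{<\omega}L_\gamma$.*

Suppose not. Take a continuous increasing chain $\langle N_\alpha:\alpha<\kappa\rangle$ of small elementary submodels of $H(\theta)$, with $\alpha\subseteq N_\alpha$, containing all the objects above. Let $C$ be the club of those $\alpha$ with $N_\alpha\cap\kappa=\alpha$.

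Using a scheme whose entries beyond $s_0$ lie in $C$, find a good $\eta\supseteq s_0$ with $\eta(n)\in C$ for all large $n$. Put $\delta=\sup\eta$ and $N=N_\delta=\bigcup_nN_{\eta(n)}$. Then $\eta\notin N$ and $L\cap N=L_\delta$. For large $n$, the model $N_{\eta(n)}$ includes $L_\gamma$ and all terms.

Put $c=\pi(a_\eta)$ and $\bar\rho=\bar\rho_\eta$. Truncate each entry of $\bar\rho$ just after its first value outside $L_\gamma$, if it has one. Call the resulting tuple $\bar\rho'$, and call its entries with a value outside $L_\gamma$ *exit nodes*. Distinct exit nodes are incomparable. By our assumption, no exit node belongs to any $A(\eta{\restriction}m)$.

*Claim (a). If tuples $\bar\mu,\bar\mu'$ from $\Omega_g\cap N$ have the same shape over $\bar\rho'$, then $\sigma(\bar\mu)$ and $\sigma(\bar\mu')$ have the same $\tau$-type over $c$, for every $\sigma$.*

First suppose there is an exit node $\nu$ such that, for each $j$, either $\mu_j=\mu_j'$ or both extend $\nu$. The tuples $\pi^{-1}\sigma(\bar\mu)$ and $\pi^{-1}\sigma(\bar\mu')$ are generated by finitely many nodes of $\Omega_f\cap N$. None of these is $\eta$, so for some $m$ none extends $\eta{\restriction}m$. By (O), $a_{\eta'}$ has the same type over these two tuples for all good $\eta'\supseteq\eta{\restriction}m$.

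Suppose $\sigma(\bar\mu)$ and $\sigma(\bar\mu')$ had different types over $c$. Then they would have different types over every such $\pi(a_{\eta'})$. By (O), some entry of each $\bar\rho_{\eta'}$ would extend $\nu$. This would put $\nu$ in $A(\eta{\restriction}m)$, a contradiction.

In general, $\mu_j$ and $\mu'_j$ extend the same exit node, if any. Treat the exit nodes one at a time, replacing the entries of $\bar\mu$ that extend the node by the corresponding entries of $\bar\mu'$. By (O), each replacement preserves the shape over $\bar\rho'$. By the special case, it preserves the type over $c$. By (O) again, the final tuple has the same shape as $\bar\mu'$ over $\bar\rho$. This proves (a).

*Claim (b). For all large $n$, every finite tuple $\bar\mu$ from $\Omega_g\cap N$ belongs to a set $Y\in N_{\eta(n)}$ such that all members of $Y\cap N$ have the same shape over $\bar\rho'$.*

Shapes are finite objects, so it suffices to treat each entry $\rho'$ of $\bar\rho'$ separately.

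- If $\rho'\in N$, take $n$ with $\rho'\in N_{\eta(n)}$ and use $\rho'$ as a parameter.
- If $\rho'\notin N$ is infinite, its values lie in $L_\gamma$, so all its finite initial segments lie in $N_{\eta(n)}$. Choose one that no entry of $\bar\mu$ extends. By (O), the shape over it determines the shape over $\rho'$.
- Otherwise $\rho'=\nu^\frown l$, with $\nu\in{}^{<\omega}L_\gamma$ and $l\notin L_\delta$. Since $G_\delta$ is convex, the elements of $L_\delta$ below $l$ are those in $\beta\times G$, for some $\beta\in\delta\cup\{\kappa\}$. Take $n$ with $\beta\in N_{\eta(n)}$. For $\mu\in N$, the shape of $(\mu,\rho')$ is determined by the shape of $(\mu,\nu)$ together with, when $\mu\supsetneq\nu$, the truth value of $\mu(\operatorname{lh}\nu)\in\beta\times G$.

In no case does $n$ depend on $\bar\mu$. This proves (b).

Fix a large $n$ and apply (b) to $\bar\mu=\bar\rho_{\eta\restriction(n+1)}$. Write $\nu_\alpha=(\eta{\restriction}n)^\frown\alpha$. The set
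$$\{\alpha<\kappa:\sigma_{\nu_\alpha}=\sigma_{\eta\restriction(n+1)}\text{ and }\bar\rho_{\nu_\alpha}\in Y\}$$
belongs to $N_{\eta(n)}$ and contains $\eta(n)$. By elementarity it contains some $\alpha<\eta(n)$. By (a), $\pi(a_{\nu_\alpha})$ and $\pi(a_{\eta\restriction(n+1)})$ have the same type over $\pi(a_\eta)$. But $\varphi_{n+1}$ distinguishes them. This contradiction proves Step 1.

**Step 2.** *Isolating one branch.*

The set $A(s)$ consists of the finite initial segments of finitely many pairwise incomparable sequences of length at most $\omega$. Call them its *branches*, and let $m(s)$ be their number. Then $m(s)$ is nondecreasing in $s$, and $m(s)\le\operatorname{lh}\bar\rho_\eta$ for every good $\eta\supseteq s$. If every $s$ had an extension with larger $m$, (†) would contradict this bound.

So $m(s)$ has a constant value $m$ above some node. Above that node we can list the branches as $z^1(s),\dots,z^m(s)$, with each $z^i$ monotone in $s$.

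For one of these maps, which we call $z$, and some node $s^*$, the following holds:
$$\text{for all }s\supseteq s^*\text{ and }\gamma<\kappa\text{ there is }s'\supseteq s\text{ such that }z(s')\text{ has a value outside }L_\gamma.\tag{6}$$
Otherwise we could extend $s$ successively $m$ times, bounding the values of $z^1,\dots,z^m$ on all further extensions. That would contradict Step 1.

By (6), every $z(s)$ with $s\supseteq s^*$ is finite. For a good $\eta\supseteq s^*$, let $z(\eta)$ be the union of the $z(s)$ with $s^*\subseteq s\subset\eta$. Each finite initial segment of $z(\eta)$ is extended by one of the finitely many entries of $\bar\rho_\eta$. Hence
$$\text{if }z(\eta)\text{ is infinite, then }z(\eta)\in\Omega_g.\tag{7}$$
Let $r(s)$ be the sequence of first coordinates of $z(s)$. By (6), (†) and (7), $z(s)$ extends to an admissible sequence. So $r(s)\in\mathrm{Seq}$.

**Step 3.** *For all $s_0\supseteq s^*$ and $\gamma<\kappa$ there is $s\supseteq s_0$ such that $r(s)$ has a value $\ge\gamma$.*

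Suppose not. For $s\supseteq s_0$, let $\mathcal D(s)$ consist of those $s'\supseteq s$ such that the second coordinates of $z(s')$ meet more cosets of $G_\gamma$ than those of $z(s)$. This set is dense above $s$: apply (6) with some $\gamma'\ge\gamma$ such that all values of $z(s)$ lie in $L_{\gamma'}$.

By (†) and (7), we obtain an admissible sequence whose first coordinates have supremum $\delta\le\gamma$, and whose second coordinates meet infinitely many cosets of $G_\gamma$. They then meet infinitely many cosets of $G_\delta$, contradicting admissibility.

**Step 4.** *Conclusion.*

We build a scheme $t\mapsto s_t$ with root $s^*$ such that $t\mapsto r(s_t)$ is also a scheme. Given $s_t$, use Step 3 to extend its one-point extensions to sequences $s^\alpha$ ($\alpha<\kappa$) such that $r(s^\alpha)\supsetneq r(s_t)$ and $\max r(s^\alpha)$ is strictly increasing in $\alpha$. Keep $\kappa$ of them for which the $r(s^\alpha)$ have the same length. These $r(s^\alpha)$ are pairwise incomparable. List the retained sequences in order as the $s_{t^\frown\alpha}$.

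Let $C$ be the club given by Lemma 6.1 for these two schemes. Shrink it so that, for $\delta\in C$ and $t\in{}^{<\omega}\delta$, all second coordinates of $z(s_t)$ vanish from $\delta$ on.

Let $\delta\in C\cap S$. There is $t\in{}^\omega\delta$ such that $\eta=s_t$ and $\zeta=\bigcup_nr(s_{t\restriction n})$ are ladders on $\delta$ of colour $f(\delta)$. Then $\eta$ is good, so $\rho=z(\eta)$ belongs to $\Omega_g$ by (7). Its first coordinates form $\zeta$, and $w_\rho=0$. By (5),
$$f(\delta)=\chi(\zeta)=g(\delta).$$
Thus $f$ and $g$ agree on $C\cap S$. ∎

## 7. Proof of Theorem B

We use two known results about a classifiable theory $T$.

- Two $L_{\infty\kappa}$-equivalent models of $T$ of size $\kappa$ are isomorphic. This is Shelah's structure theorem [Sh, XIII, §1], in the form stated in [HKM1, §2]. For $\kappa=2^{\aleph_0}$ one uses its version for $L_{\infty\omega_1}$ with dimension quantifiers; see [BH].
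- Let $=^2_\omega$ be equality of subsets of $S$ modulo the nonstationary ideal. Then ${=^2_\omega}\not\le_B{\cong_T}$ [FHK, Theorem 77].

**Lemma 7.1.** *If $T$ is classifiable, then ${\cong_T}\le_cE_\omega$.*

*Proof.* Enumerate ${}^{<\kappa}\kappa$ as $\langle\bar c_\alpha:\alpha<\kappa\rangle$. For a model $M$ with universe $\kappa$, let $\ell_M(\alpha_0,\dots,\alpha_{n-1})\in H(\kappa)$ record the lengths and the joint quantifier-free type of $\bar c_{\alpha_0},\dots,\bar c_{\alpha_{n-1}}$ in $M$.

For $\delta\le\kappa$ and functions $\ell,\ell'$ on ${}^{<\omega}\delta$, consider the following game of length $\omega$. Two players build sequences $t,t'$. In each round, I appends an ordinal below $\delta$ to one sequence and II appends one to the other. Player II wins if $\ell(t)=\ell'(t')$ after every round. Write $\ell\approx_\delta\ell'$ if II has a winning strategy. This is an equivalence relation.

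The relation $\ell_M\approx_\kappa\ell_{M'}$ is $L_{\infty\kappa}$-equivalence, and hence isomorphism for models of $T$. The game is closed and therefore determined. Club many $\delta$ are closed under a winning strategy of the winning player. For those $\delta$,
$$M\cong M'\iff\ell_M{\restriction}{}^{<\omega}\delta\ \approx_\delta\ \ell_{M'}{\restriction}{}^{<\omega}\delta .$$

For $\delta\in S$, inject the $\approx_\delta$-classes of $\delta$-approachable functions into $W_\delta$. This is possible because there are at most $|\delta|^{\aleph_0}$ of them. Let $f_M(\delta)$ be the code of the class of $\ell_M{\restriction}{}^{<\omega}\delta$ if that function is $\delta$-approachable, and $0$ otherwise.

The map $M\mapsto f_M$ is continuous. If $M\cong M'$, then $f_M$ and $f_{M'}$ agree at all points of $S$ in some club. Otherwise they differ at all points of $S$ in some club. ∎

Now let $T$ be classifiable and $T'$ non-classifiable. If $T'$ is unsuperstable, Lemma 7.1 and Theorem D give
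$${\cong_T}\le_cE_\omega\le_c{\cong_{T'}},$$
and clearly ${=^2_\omega}\le_cE_\omega$. If $T'$ is superstable, it has DOP or OTOP, and $\cong_{T'}$ is complete by Theorem A.

In both cases, $\cong_T$ and $=^2_\omega$ reduce continuously to $\cong_{T'}$. Since ${=^2_\omega}\not\le_B{\cong_T}$, we conclude that ${\cong_{T'}}\not\le_B{\cong_T}$. ∎

The proof also gives the following. The first part answers the question about theories with DOP raised in [Mo2, §1.1].

**Corollary 7.2.** *Let $T$ be a countable complete theory.*

1. *$T$ is non-classifiable if and only if ${=^2_\omega}\le_c{\cong_T}$.*
2. *If $T$ is superstable or unstable, then $T$ is non-classifiable if and only if $\cong_T$ is complete.*
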